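\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\nn}{\mathbf{n}}

\title{Desingularization of Immersed Mean Curvature Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

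\begin{abstract}
Consider a mean curvature flow of closed oriented immersed surfaces in an oriented three-manifold, whose self-intersections are transverse double curves. We prove that on every compact time interval it is a limit of smooth flows of closed \emph{embedded} surfaces. No symmetry, self-similarity or nondegeneracy is assumed. The embedded flows carry Scherk towers along the moving double curves. The limiting density of their handles obeys a linear backward heat equation, and every normalized positive solution of this equation occurs.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background and the main result}
A family of surfaces $M_t$ in a Riemannian three-manifold $N$ is a \emph{mean curvature flow} (MCF) if
\[
V=H.
\]
Here $\nu$ is a unit normal, $V\nu$ is the normal velocity and $H\nu$ is the mean curvature vector.

The regularity theory of embedded flows in $\R^3$, from Ilmanen \cite{I2} to Bamler--Kleiner \cite{BK}, rests on a bound for the genus. After a conical singularity there may be no bound that holds for all continuations. Shao and Zou \cite{SZ} found self-expanders of unbounded genus asymptotic to a single cone. Hoffman, Mart\'in and White \cite{HMW} did the same for the cone of a shrinker, which disproved the Genus Reduction Conjecture of \cite{I1}. Chen \cite{Ch} realized their examples, for a time depending on the expander, as continuations of the flow of one closed surface.

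This makes it necessary to understand embedded flows of very large genus. Shao and Zou showed that their expanders subconverge to a plane and an annulus crossing along a circle. Two questions follow. \emph{Which crossing flows are limits of smooth embedded flows? How do the handles move?}

For minimal surfaces and solitons, the first question is the desingularization problem. It was solved for periodic or rotationally symmetric configurations by Traizet \cite{T} and Kapouleas \cite{K1}. Certain translators and shrinkers were treated by Nguyen \cite{N1,N2} and Kapouleas--Kleene--M{\o}ller \cite{KKM}. Kapouleas \cite{K2} announced and outlined a theorem for minimal surfaces without symmetry, under nondegeneracy hypotheses; see also \cite{J} for a recent application of desingularization to the Plateau problem. All these constructions are elliptic. To our knowledge, no general flow has been desingularized. We show that for transverse double curves there is no obstruction.

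\begin{definition}\label{def:crossing}
Let $N$ be an oriented Riemannian three-manifold, $\Sigma$ a closed oriented surface, not necessarily connected, and $I$ an open interval. A \emph{crossing flow} is a smooth MCF of immersions $F_t:\Sigma\to N$, $t\in I$, such that the following hold.
\begin{enumerate}[(i)]
\item No point has more than two preimages under $F_t$.
\item At each double point the two sheets are transverse.
\end{enumerate}
\end{definition}

The double points form a smoothly moving union $\Gamma_t$ of disjoint circles. We parametrize $\Gamma_t$ so that its points move orthogonally to it. We write $\ell$ for arclength and $\theta\in(0,\pi)$ for the angle between the sheets. Let $S_\theta$ be one period of the singly periodic Scherk surface with angle $\theta$ and period $2\pi$. Let $\nu_3$ be the component of its normal along the axis, and set
\[
\sigma(\theta):=\int_{S_\theta}\nu_3^2\,dA=\sigma(\pi-\theta).
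\]

\begin{definition}
A \emph{handle density} is a smooth positive function $\rho$ on $\Gamma_t$, $t\in I$, with integral $1$ over each component, such that
\begin{equation}\label{eq:rho}
\partial_t(\rho\,d\ell)=-\partial_\ell\bigl(2\,\partial_\ell\rho-\rho\,\partial_\ell\log\sigma(\theta)\bigr)\,d\ell .
\end{equation}
\end{definition}

Equation \eqref{eq:rho} is linear and backward parabolic. Any smooth positive normalized function at one time therefore determines a handle density at all earlier times. In particular, handle densities exist near every compact subinterval of $I$.

\begin{theorem}\label{thm:main}
Let $F$ be a crossing flow with $k$ double curves, let $\rho$ be a handle density, and let $J\subset I$ be a compact interval. For every sufficiently large integer $m$ there is a smooth MCF $\{M_t[m]\}_{t\in J}$ of closed embedded surfaces with Euler characteristic $\chi(\Sigma)-2km$. Moreover, the following hold for $t\in J$ as $m\to\infty$.
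\begin{enumerate}[(i)]
\item $M_t[m]$ converges to $F_t(\Sigma)$ as a varifold, and smoothly with multiplicity $1$ away from $\Gamma_t$, uniformly in $t$.
\item After dilation by $m$ about a point $x\in\Gamma_t$, the surfaces subconverge smoothly to a Scherk surface of period $1/\rho(x,t)$ whose wings are parallel to the two sheets.
\item If $K$ is the Gauss curvature of $M_t[m]$, then $-\frac{1}{4\pi m}K\,dA$ converges weakly to the measure $\rho\,d\ell$ on $\Gamma_t$.
\end{enumerate}
\end{theorem}

\begin{remark}[The time scale]
The handles have size $1/m$, so standard short-time existence controls them for a time of order $m^{-2}$. In Theorem \ref{thm:main} they survive on an interval that is independent of $m$ and need not be short.
\end{remark}

\begin{remark}[Surfaces with boundary and the Shao--Zou limit]\label{rem:boundary}
The theorem also holds for compact $\Sigma$ with boundary, if the double curves lie in the interior. No boundary condition is imposed, and an arbitrarily thin collar is discarded.

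This applies to large compact pieces of the flow generated by the plane and annulus of \cite{SZ}. There $\theta=\pi/2$ and $\Gamma_t$ is a circle of radius $R\sqrt t$. If $s$ is the polar angle, then
\[
\rho\,d\ell=\tfrac1{2\pi}\bigl(1+a\,t^{2n^2/R^2}\cos ns\bigr)\,ds,\qquad n\in\mathbb N,
\]
solves \eqref{eq:rho}. The uniform spacing of the handles in \cite{SZ} is the case $a=0$. Every small $a\ne0$ gives embedded flows with the same limit which are not self-expanding.
\end{remark}

\subsection*{Superposition of flows}
Any two flows can be added as measures. When they cross transversely, the sum lies in the closure of the smooth embedded flows.

\begin{corollary}\label{cor:super}
Give each component of a crossing flow a positive integer multiplicity. The resulting flow of varifolds is a limit of smooth flows of closed embedded surfaces, defined on intervals exhausting $I$.
\end{corollary}

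The corollary applies with $I=\R$ to minimal surfaces with transverse double curves, whether or not they have Jacobi fields. Two great spheres in $\mathbb S^3$ meeting at any angle are an example.

\subsection*{Multiplicity and concentration of genus}
Tangent flows of a smooth closed embedded flow in $\R^3$ have multiplicity one \cite{BK}. This is lost in limits of such flows, even if the limit has multiplicity one before its final time.

\begin{corollary}\label{cor:mult}
There are smooth flows of closed connected embedded surfaces in $\R^3$, defined on intervals exhausting $[-1,0)$, whose limit has multiplicity one for $t<0$ and has the round sphere of multiplicity two as its tangent flow at the spacetime origin.
\end{corollary}

Because of the sign in \eqref{eq:rho}, the flow does not smooth out the distribution of the handles. For example, it can gather almost all of them near one point.

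\begin{corollary}\label{cor:conc}
Let $F$ be a crossing flow and $[t_0,t_1]\subset I$. Prescribe a probability measure on each component of $\Gamma_{t_1}$. Then there are integers $m_j\to\infty$ and smooth embedded flows on $[t_0,t_1]$, of Euler characteristic $\chi(\Sigma)-2km_j$ and converging to $F$, for which $-K\,dA/(4\pi m_j)$ converges at time $t_1$ to the prescribed measures.
\end{corollary}

We do not treat triple points, tangencies or the conical time itself. We also do not claim that every sequence of embedded flows converging to $F$ obeys \eqref{eq:rho}.

\subsection*{Idea of the proof of Theorem \ref{thm:main}}
Put $\eps=1/m$. As in \cite{K1,K2}, we replace each double curve by a Scherk tower with slowly varying angle and period. We treat the phase of the tower as an unknown function, in the manner of Whitham's modulation theory \cite{W}, and correct the surface to any order in $\eps$. The obstructions come from the three translations of the tower. The two transverse translations lead to a forward parabolic problem on $\Sigma$. The axial translation leads to \eqref{eq:rho}.

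The main difficulty is to invert the linearized operator. Solving forward from zero data could lose a factor $e^{C/\eps^2}$. We leave the initial data free instead, and argue by duality from a Carleman estimate of the kind used for backward uniqueness \cite{LM,AN}. For this we choose a weight that makes the spatial operator self-adjoint up to a harmless term. Such a weight exists because the speed of the handles is the derivative of a function on $\Gamma_t$, namely $\log(\rho^2/\sigma)$. We then bound the time derivative of the associated quadratic form uniformly in $\eps$ (Proposition \ref{prop:Qdot}). The proof cuts the tower into half periods and uses the Neumann spectrum of the hemisphere. The use of the Gauss map to study the Jacobi operator follows \cite{MR,K1}.

\section{Preliminaries and notation}

\subsection*{Preliminaries}
We call $H-V$ the \emph{defect} of a moving surface. Under a normal variation of speed $w$, its derivative is $-\Dcal w$, where
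\begin{equation}\label{eq:D}
\Dcal w:=\partial_t^\perp w-\Delta w-\bigl(|A|^2+\operatorname{Ric}(\nu,\nu)\bigr)w
\end{equation}
and $\partial_t^\perp$ is the derivative along the normal motion. If the surface is one-sided, $w$ is read as a section of the normal bundle. This changes nothing below, since our surfaces are two-sided near $\Gamma_t$.

Give $\R^2\times(\R/2\pi\Z)$ coordinates $(X,y)$ and the flat metric $(dX^1)^2+2\cos\theta\,dX^1dX^2+(dX^2)^2+dy^2$. The Scherk surface is
\[
S_\theta=\{\sinh X^1\sinh X^2+\cos\theta\cosh X^1\cosh X^2=\cos y\}.
\]
A function is \emph{decaying} if it and its derivatives are $O(\varpi)$, where $\varpi:=e^{-\delta|X|}$. The rate $\delta\in(0,1)$ will be decreased finitely many times, which absorbs polynomial factors. We use the following classical facts; see \cite[Section 2]{K1}.
\begin{enumerate}[(i)]
\item $S_\theta$ is an embedded minimal four-punctured sphere. On each end one of the coordinates $X^1,X^2$, denoted $X^\parallel$, tends to $\pm\infty$. The other, denoted $X^\perp$, equals $\pm\log\tan(\theta/2)$ plus a decaying function.
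\item Let $e_1,e_2$ be orthonormal bisectors of the $X$-axes, and $e_3=\partial_y$. The reflection $R_n$ reversing $e_n$ preserves $S_\theta$. The function $\nu_n=\nu\cdot e_n$ is odd under $R_n$ and even under the other two reflections. It vanishes only on the fixed set of $R_n$, and only to first order. The function $\nu_3$ decays, while $\nu_1,\nu_2$ have nonzero limits on the ends.
\item The Gauss map is a conformal diffeomorphism onto $\mathbb S^2$ minus four points of the equator. It takes the half period $\Ccal=S_\theta\cap\{0\le y\le\pi\}$ to a hemisphere, and
\[
L:=\Delta+|A|^2=\tfrac12|A|^2(\Delta_{\mathbb S^2}+2).
\]
\end{enumerate}
We call vectors in the span of $e_1,e_2$ \emph{horizontal}. The angle $\theta$ stays in a compact subset of $(0,\pi)$. We identify each $S_\theta$ with $S:=S_{\pi/2}$ by diffeomorphisms which depend smoothly on $\theta$, commute with the $R_n$, and preserve $(X^\parallel,y)$ on the ends.

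\begin{lemma}\label{lem:cell}
Let $f$ be decaying with $\int_{S_\theta}f\nu=0$. Then $Lw=f$ has a solution which on each end is a constant plus a decaying function. It can be chosen to depend smoothly on $(f,\theta)$.
\end{lemma}

\begin{proof}
At spherical distance $d$ from a puncture, $f/|A|^2=O(d^{\delta-2})$. So $f/|A|^2\in L^p(\mathbb S^2)$ for some $p>1$, and it is orthogonal to the kernel of $\Delta_{\mathbb S^2}+2$. There is thus a solution $w\in W^{2,p}(\mathbb S^2)$, unique if taken orthogonal to the kernel. It is H\"older continuous, so it converges exponentially on each end.

On the ends $L$ is an exponentially small perturbation of the Laplacian of the cylinder, whose indicial roots are integers. This gives convergence at the rate $\delta$, with derivatives. Smooth dependence follows because, after the identification with $S$, we have a smooth family of Fredholm operators with kernels of constant dimension.
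\end{proof}

On the half period, let
\[
Q_\theta(f):=\int_{\Ccal}\bigl(|A|^2f^2-|\nabla f|^2\bigr),\qquad
\|f\|_{\Ccal}^2:=\int_{\Ccal}\bigl(|\nabla f|^2+\varpi f^2\bigr).
\]
The first integral is taken on $S_\theta$ and the second on $S$.

\begin{lemma}\label{lem:half}
The functions $\nu_1,\nu_2$ lie in the null space of $Q_\theta$. Suppose that $f$ is smooth on $\Ccal$, vanishes for large $|X|$, and satisfies $\int_\Ccal f|A|^2=0$. Then there is a horizontal vector $a$ such that, for all large $R$,
\[
-Q_\theta(f)\ge c\|f-a\cdot\nu\|_\Ccal^2,\qquad
|a|^2\le CR\,\|f-a\cdot\nu\|_\Ccal^2+\frac CR\int_\Ccal f^2 .
\]
\end{lemma}

\begin{proof}
On the hemisphere, $Q_\theta(f)=\int(2f^2-|\nabla f|^2)$ and $f$ has mean zero. The Neumann eigenvalues are $0,2,2,6,\dots$, and $\nu_1,\nu_2$ span the eigenspace of $2$. Let $a\cdot\nu$ be the projection of $f$ to this space. Since $\varpi/|A|^2\in L^p$ for some $p>1$, the $H^1$ norm of the hemisphere controls $\|\cdot\|_\Ccal$. This gives the first inequality.

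Integration along the ends gives $\int_{|X|\le R}u^2\le CR^2\|u\|_\Ccal^2$ for every $u$. Also $\int_{|X|\le R}(a\cdot\nu)^2\ge cR|a|^2$. Taking $u=f-a\cdot\nu$ gives the second inequality.
\end{proof}

\subsection*{Notation}
We describe the construction near one component of $\Gamma_t$; the others are treated at the same time in the same way. The two sheets are not exchanged along the curve, because the cross product of their oriented normals is a nonzero tangent vector to it.

Choose time-dependent coordinates $(x^1,x^2,s)$, $s\in\R/2\pi\Z$, in which the sheets are $\{x^2=0\}$ and $\{x^1=0\}$. Along $\Gamma_t=\{x=0\}$ we require that $\partial_{x^1},\partial_{x^2}$ be unit vectors orthogonal to $\Gamma_t$, making the angle $\theta$, and that points with fixed $s$ move orthogonally to $\Gamma_t$. After reparametrizing $F$, the preimage of $\Gamma_t$ and the coordinates near it do not depend on $t$.

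Let $\widehat\Sigma$ be $\Sigma$ cut along this preimage. It has four boundary collars, the \emph{wings}, indexed by $j$ and corresponding to the ends of $S_\theta$. On each wing we write $x^\parallel$ for the coordinate along it and $x^\perp$ for the other one. Fix tubular neighborhoods of the immersions $F_t$ whose fibre coordinate is $x^\perp$ on the wings. Graphs over $\widehat\Sigma$ are taken in these neighborhoods.

For a function $U$ on $\widehat\Sigma$, we write $U_j$ for its restriction to wing $j$, extended smoothly across the cut. We write $[U]$ and $[\partial U]$ for the pairs of jumps of $U$ and $\partial_{x^\parallel}U$ across the two cuts.

Throughout, $\eps=1/m$, and constants do not depend on $\eps$. We work on a neighborhood of $J$, which may be shrunk finitely many times.

\section{Construction of approximate flows}

\subsection*{The surfaces and their defect}
The surfaces are built from the following data, all smooth in $t$ and in $\eps\ge0$:
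\begin{itemize}
\item a phase $\varphi(s,t)$ with $\varphi_s>0$ and $\varphi(s+2\pi,t)=\varphi(s,t)+2\pi$;
\item a translation $c(s,t)\in\R^2$;
\item a function $U$ on $\widehat\Sigma$;
\item a decaying function $v(\cdot,s,t)$ on $S$.
\end{itemize}
Put $q:=1/\partial_\ell\varphi$ and $o_j:=c^\perp\pm q\log\tan(\theta/2)$, with the sign of $x^\parallel$ on wing $j$. We require
\begin{equation}\label{eq:match}
U_j|_{x^\parallel=0}=o_j+\eps d_j
\end{equation}
for smooth functions $d_j$.

Let $\chi_j$ be cutoff functions of the four ends of $S$. Let $\nn$ be a vector field transverse to $S_\theta$ and equal to $\partial_{X^\perp}$ on their supports. Near each end this prescribes $\nn$ only up to a sign; we absorb that sign into $\chi_j$, so that $\chi_j\nn=\partial_{X^\perp}$ far out on end $j$. Define
\[
W:=\sum_j\chi_j\cdot\Bigl(U_j\bigl(\eps(qX^\parallel+c^\parallel),s,t\bigr)-o_j\Bigr)+\eps v .
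\]
Displace $S_{\theta(s,t)}$ by $q^{-1}W\nn$, apply the map $(X,y)\mapsto(qX+c,y)$, and call the result $\mathbf S_{s,t}$. Near $\Gamma_t$ set
\[
M_t:=\{(x,s):\ (x/\eps,\ \varphi(s,t)/\eps)\in\mathbf S_{s,t}\}.
\]
On wing $j$ this is the graph $x^\perp=\eps U_j+\eps\cdot(\text{decaying})$. We cut off the decaying term at a fixed distance from $\Gamma_t$, which causes an error $O(e^{-c/\eps})$, and continue $M_t$ as the graph of $\eps U$.

For small $\eps$ the surface $M_t$ is closed and embedded. After dilation by $1/\eps$ it has uniformly bounded geometry and a tubular neighborhood of uniform width. Each period of a tower has Euler characteristic $-2$, so $\chi(M_t)=\chi(\Sigma)-2km$.

To compute the defect, write $\mathbf S_{s,t}$ locally as the zero set of a function of $(X,y,s,t)$ and substitute
\[
\eps\partial_x\to\partial_X,\qquad \eps\partial_s\to\varphi_s\partial_y+\eps\partial_s,\qquad \eps^2\partial_t\to\eps\varphi_t\partial_y+\eps^2\partial_t .
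\]
This shows that $\eps(H-V)$ is the restriction of a function of $(s,t)$ and of a point of $S$. That function is smooth up to $\eps=0$ and involves $\varphi$ only through its derivatives. It vanishes at $\eps=0$ because $S_\theta$ is minimal.

Let $\Rcal$ be the defect of the graph of $\eps U$. Since $F$ is an MCF,
\[
\Rcal=\eps\Pcal U+O(\eps^2),
\]
where $\Pcal$ is a linear parabolic operator with smooth coefficients on $\Sigma$. On the ends, $\mathbf S_{s,t}$ differs from the rescaled graph by a decaying function. With the appropriate orientations, therefore,
\begin{equation}\label{eq:split}
\eps(H-V)=\eps\sum_j\chi_j\Rcal_j+\Ical ,
\end{equation}
where $\Ical$, its Taylor coefficients in $\eps$ and its Taylor remainders are decaying. The extension of $U_j$ is used only where $|x^\parallel|\le C\eps$, so only its Taylor series at the cut matters.

By \eqref{eq:match}, $W$ is $\eps$ times a smooth function. Regarding $d=(d_j)$ as part of the data, we obtain
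\begin{equation}\label{eq:Psi}
\Ical=\eps\Psi+\eps^2\widetilde\Psi,\qquad \Psi=q^{-2}Lw_1+E(\varphi,c),
\end{equation}
\[
w_1=\Bigl(\sum_j\chi_j\cdot\bigl(d_j+(qX^\parallel+c^\parallel)\,\partial U_j|_{x^\parallel=0}\bigr)+v\Bigr)\,\nn\cdot\nu .
\]
Here $\widetilde\Psi$ depends smoothly on $\eps$, the data and their derivatives. The term $E(\varphi,c)$ is the limit as $\eps\to0$ of the defect of the surface built with $W=0$. It is decaying because $\Psi$ and $Lw_1$ are.

\subsection*{The balancing conditions}
Define
\[
\Acal:=\partial_t+2\partial_\ell^2-(\partial_\ell\log\sigma(\theta))\,\partial_\ell .
\]

\begin{lemma}\label{lem:balance}
Let $n_1,n_2$ be unit normals of the two sheets, and let $\nu^{\rm hor}$ be the horizontal part of $\nu$. With suitable signs of $n_1,n_2$,
\begin{align}
\int_{S_\theta}\Psi\,\nu_3&=\sigma q\,\Acal\varphi,\label{eq:axial}\\
\int_{S_\theta}\Psi\,\nu^{\rm hor}&=\frac{2\pi\sin\theta}{q}\bigl([\partial U]_1n_1+[\partial U]_2n_2\bigr)+B_0+B_1c.\label{eq:hor}
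\end{align}
The vector $B_0$ and the matrix $B_1$ depend only on $(s,t)$ and derivatives of $\varphi$.
\end{lemma}

\begin{proof}
By Green's formula, $L$ of a function of polynomial growth is orthogonal to the decaying Jacobi field $\nu_3$. Against $\nu^{\rm hor}$, the four ends contribute the first term of \eqref{eq:hor}. It remains to consider $E$.

Fix $(s,t)$ and let $\lambda=\eps q$. Use arclength along $\Gamma_t$, and linear coordinates relative to the frame $e_1,e_2$ across it. The metric is then Euclidean along the axis. Dilate by $1/\lambda$ and centre the coordinates $(X,z)$ on the tower. To first order in $\lambda$, the moving surface differs from the static Euclidean Scherk surface in five ways, and $E$ is the sum of their contributions.

\emph{(a) Velocity.} The tower moves with velocity $-q\varphi_te_3$ plus a horizontal vector independent of the data. By parity, the contribution to \eqref{eq:axial} is $\sigma q\varphi_t$.

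\emph{(b) Variation of the period.} The displacement is $\lambda(q_\ell/q)(zX+\frac12z^2e_3)$. With $P=(X,z)$, we have
\[
zX+\tfrac12z^2e_3=\bigl(zP-\tfrac12|P|^2e_3\bigr)+\tfrac12|X|^2e_3 .
\]
The last term is periodic, so it contributes nothing to \eqref{eq:axial}. On a minimal surface,
\[
L(z\,P\cdot\nu)=2\nabla z\cdot d\nu(P^\top),\qquad
L(\tfrac12|P|^2\nu_3)=2\nu_3+2P^\top\cdot d\nu(\nabla z).
\]
As $d\nu$ is symmetric, the difference is $-2\nu_3$. The contribution is $-2\sigma q_\ell/q$.

\emph{(c) Variation of the angle.} Let $w$ be the Jacobi field generated by the family $S_\theta$. The normal displacement is $\lambda\theta_\ell zw$, and $L(zw)=2\nabla z\cdot\nabla w$. The variation $w$ preserves the area element and changes $\nu_3$ by $-\nabla z\cdot\nabla w$. Hence $\sigma'=-2\int\nu_3\nabla z\cdot\nabla w$, and the contribution is $-\sigma'\theta_\ell$.

\emph{(d) Variation of the translation.} This gives $2\nabla z\cdot\nabla(b\cdot\nu)$ for a horizontal vector $b$. That function is odd under $R_3$ and under $R_1R_2$, so it is orthogonal to $\nu_1,\nu_2,\nu_3$. Derivatives of $c$ occur nowhere else.

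\emph{(e) The ambient metric.} Its first order perturbation is linear in $X+c/q$ and independent of $z$. So its effect is affine in $c$, and this proves \eqref{eq:hor}. The part of the perturbation that is even under $R_3$ contributes nothing to \eqref{eq:axial}. The remaining part is $2\alpha\,dz$, where $\alpha$ is a horizontal one-form with affine coefficients. Write $\alpha$ as $du$ plus a multiple of the rotation form. The rotation form is odd under $R_1$ and contributes nothing. The tensor $2\,du\,dz$ is the Lie derivative of the metric along $u(X)e_3$. It changes $H$ by $L(u\nu_3)$, which is orthogonal to $\nu_3$.

The sum is $\sigma q\varphi_t-2\sigma q_\ell/q-\sigma'\theta_\ell$. Since $q=1/\varphi_\ell$, this equals $\sigma q\Acal\varphi$.
\end{proof}

Choose $\varphi_0$ with $\partial_\ell\varphi_0=2\pi\rho$. Equation \eqref{eq:rho} says that $\Acal\varphi_0$ depends only on $t$. After adding a function of $t$ to $\varphi_0$, we have $\Acal\varphi_0=0$. With $q_0=1/(2\pi\rho)$, this says that the speed of the handles is
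\begin{equation}\label{eq:speed}
-q_0\,\partial_t\varphi_0=\partial_\ell\log(\rho^2/\sigma).
\end{equation}

\begin{proposition}\label{prop:formal}
For every $p\ge1$ there are data with $\varphi=\varphi_0+O(\eps)$ such that $\Ical$ and $\Rcal$ are $O(\eps^{p+1})$. In particular $H-V=O(\eps^p)$.
\end{proposition}

\begin{proof}
We use transmission problems of the form
\begin{equation}\label{eq:trans}
\Pcal U=f\ \text{ on }\widehat\Sigma,\qquad [U]=f_1,\qquad[\partial U]=f_2+Bc,
\end{equation}
where $c$ is the pair of means of the boundary values of $U$ at the two cuts. These are solvable for all smooth $f,f_1,f_2,B$. Indeed, after subtracting a function with jump $f_1$, one has a weak parabolic problem in $H^1(\Sigma)$. The term $Bc$ is of lower order by the trace inequality. Difference quotients in $s$ and $t$, together with the equation, give smoothness on $\widehat\Sigma$ after the initial time (cf.\ \cite[Chapter III]{LSU}).

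\emph{The case $p=1$.} Take $\varphi=\varphi_0$, so that \eqref{eq:axial} vanishes. Since $n_1,n_2$ are independent, the conditions
\[
\Pcal U=0,\qquad U_j|_{x^\parallel=0}=o_j,\qquad\int_{S_\theta}\Psi\nu^{\rm hor}=0
\]
form a problem of type \eqref{eq:trans}. Its solution gives $U$ and $c$. Lemma \ref{lem:cell} now gives $d$ and $v$ with $\Psi=0$. To arrange \eqref{eq:match}, add to $U$ the product of $\eps$ and any smooth function with boundary values $d_j$. Then $\Ical$ and $\Rcal$ are $O(\eps^2)$.

\emph{From $p$ to $p+1$.} Let $\Ical_*$ and $\Rcal_*$ be the coefficients of $\eps^{p+1}$ in $\Ical$ and $\Rcal$. Add
\[
\eps^p(\varphi',\ c',\ U'+\eps U'',\ v')
\]
to the data. We require the boundary values of $U'$ to be the linearization of $o_j$ in the direction $(\varphi',c')$. Then $d$ changes by $\eps^pd'+O(\eps^{p+1})$, and $d'$ can be prescribed freely through $U''$.

By \eqref{eq:Psi}, the new coefficients of $\eps^{p+1}$ are $\Ical_*+\Psi'$ and $\Rcal_*+\Pcal U'$. Here $\Psi'$ is the linearization of $\Psi$ at the data for $\eps=0$. We make both vanish in three steps.

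First solve
\[
\sigma q_0\Acal\varphi'=-\int_{S_\theta}\Ical_*\nu_3
\]
backward in time. By \eqref{eq:axial} and $\Acal\varphi_0=0$, the function $\Ical_*+\Psi'$ is now orthogonal to $\nu_3$, whatever the other corrections are. Next impose $\Pcal U'=-\Rcal_*$, the boundary values above, and orthogonality to $\nu^{\rm hor}$. By \eqref{eq:hor} this is a problem of type \eqref{eq:trans} for $(U',c')$. Finally, Lemma \ref{lem:cell} gives $d'$ and $v'$ with $\Ical_*+\Psi'=0$.
\end{proof}

\subsection*{Geometry of the approximate flows}
From now on $p=10$. Let $S^{(m)}$ be the $m$-fold cover of $S$, with $y\in\R/2\pi m\Z$. It is the union of the $2m$ half periods
\[
\Ccal_i=\{i\pi\le y\le(i+1)\pi\}.
\]
A point of $S^{(m)}$ determines a point of $\mathbf S_{s,t}$ for each $s$. For exactly one $s$, the lifted last coordinate of that point equals $\varphi(s,t)/\eps$. This parametrizes $M_t$ near $\Gamma_t$ by a fixed region of $S^{(m)}$.

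At a fixed distance from $\Gamma_t$, this parametrization has bounded derivatives in $(\eps X^\parallel,\eps y,t)$. It therefore extends to a parametrization of $M_t$ by a fixed surface, with bounded derivatives away from $\Gamma_t$. Let $D_t$ be the time derivative in this parametrization and $V\nu+Z$ its velocity, so that
\[
D_t=\partial_t^\perp+Z\cdot\nabla .
\]
Put $r=\eps(1+|X|)$ near $\Gamma_t$. Extend it, independently of $t$, so that it is comparable to $1$ elsewhere and $|\nabla r|\le C$. If $g$ is the induced metric, the construction gives
\begin{equation}\label{eq:bounds}
|V|+|H|+|Z|+|D_tg|+r|A|+r^2\bigl|D_t|A|^2\bigr|\le C .
\end{equation}

Choose a smooth function $h$ on spacetime, independent of $\eps$, with the following two properties on $\Gamma_t$. It equals $\log(\rho^2/\sigma)$, and the part of its gradient normal to $\Gamma_t$ is the velocity of $\Gamma_t$. On $M_t$ define
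\[
d\mu:=e^h\,dA,\qquad \Lcal:=\Delta+\nabla h\cdot\nabla+|A|^2 .
\]
The operator $\Lcal$ is self-adjoint in $L^2(d\mu)$. Let $\theta_i,q_i,h_i$ be the values of $\theta,q,h$ at the point of $\Gamma_t$ where $\varphi=\eps i\pi$. Their time derivatives are bounded.

\begin{lemma}\label{lem:geom}
The following estimates hold, and remain true after applying $D_t$ or $\eps\nabla$ to the error terms.
\begin{enumerate}[(i)]
\item On $\Ccal_i$, with $g_i,A_i,dA_i$ denoting the quantities of $S_{\theta_i}$,
\[
g=\eps^2q_i^2\bigl(g_i+O(r)\bigr),\qquad h=h_i+O(r),
\]
\[
|A|^2dA=\bigl(|A_i|^2+O(\eps\varpi+\eps^2)\bigr)dA_i .
\]
\item $Z-\nabla h=O(r)$.
\item For each small $r_0>0$ and all sufficiently small $\eps$, there is a function $\zeta$ supported in $\{r\le r_0\}$ such that $\zeta=q_i\nu_3+O(\eps\varpi)$ on $\Ccal_i$, and $\Lcal\zeta=O(\varpi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $\Ccal_i$ the coordinate $s$ varies by $O(\eps)$, and $|x|=O(r)$. Where $|X|$ is bounded, the claims follow from smoothness in $\eps$. On the wings the surface is the graph of $\eps U+\eps\cdot(\text{decaying})$, with $x^\parallel=\eps(qX^\parallel+c^\parallel)$. The dependence of $q$ on $s$ gives a shear of relative size $O(r)$. The graph of $\eps U$ has bounded curvature, which accounts for the term $\eps^2$.

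(ii) At a fixed point of $S^{(m)}$ we have $D_tx=O(r)$ and $D_ts=-\varphi_t/\varphi_s+O(\eps)$. By \eqref{eq:speed} and the choice of $h$, the velocity is the ambient gradient of $h$ up to $O(r)$. Take tangential parts.

(iii) Replacing $\varphi$ by $\varphi-\eps\tau$ gives a one-parameter family of approximate flows with the same defect estimate. Let $\eps\zeta$ be its normal speed at $\tau=0$. This family translates $\mathbf S_{s,t}$ in $y$, and the ends depend on $y$ only through decaying terms. So $\zeta=q_i\nu_3+O(\eps\varpi)$.

By \eqref{eq:D}, $\Dcal\zeta=O(\eps^{9})$. Direct differentiation gives $\Dcal\zeta=O(\eps^{-2}\varpi)$. Taking the geometric mean and decreasing $\delta$, we get $\Dcal\zeta=O(\varpi)$. Now
\begin{equation}\label{eq:DL}
\Dcal=D_t-\Lcal-(Z-\nabla h)\cdot\nabla-\operatorname{Ric}(\nu,\nu),
\end{equation}
so (ii) gives $\Lcal\zeta=O(\varpi)$. Cutting off $\zeta$ in $\{r_0/2\le r\le r_0\}$ causes errors that are absorbed by one more decrease of $\delta$, independent of $r_0$.
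\end{proof}

\section{The linearized equation}

Write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(M_t,d\mu)$. Let
\[
Q(w):=\langle\Lcal w,w\rangle=\int\bigl(|A|^2w^2-|\nabla w|^2\bigr)d\mu,\qquad
\Ecal(w):=\|\Lcal w\|\,\|w\|+\|w\|^2 .
\]
Pairing $\Lcal w$ with $r^2w$ and using $r|A|+|\nabla r|\le C$ gives
\begin{equation}\label{eq:rgrad}
\|r\nabla w\|^2\le C\Ecal(w).
\end{equation}
Let $\dot Q$ be the time derivative of $Q$, with $w$ held fixed in our parametrization. Its potential can be as large as $\eps^{-2}$. The following estimate is the main step of the proof.

\begin{proposition}\label{prop:Qdot}
For small $\eps$ and every smooth $w$, we have $|\dot Q(w)|\le C\Ecal(w)$.
\end{proposition}

\begin{proof}
We choose a small radius $r_0$, then a small width $\beta$, and then take $\eps$ small.

\emph{Step 1: localization.} Let $\vartheta_1^2+\vartheta_2^2=1$, where $\vartheta_1,\vartheta_2$ are functions of $r$ supported in $\{r\le r_0\}$ and $\{r\ge r_0/2\}$ respectively. Then
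\[
Q(w)=Q(\vartheta_1w)+Q(\vartheta_2w)+\int\bigl(|\nabla\vartheta_1|^2+|\nabla\vartheta_2|^2\bigr)w^2d\mu .
\]
By \eqref{eq:bounds} and \eqref{eq:rgrad}, the time derivatives of the last two terms are $O(\Ecal(w))$. Also $\Ecal(\vartheta_1w)\le C\Ecal(w)$. So we may assume that $w$ is supported in $\{r\le r_0\}$ near one double curve. We extend such functions by zero to $S^{(m)}$.

\emph{Step 2: freezing the coefficients.} Let $Q_i$ be the form $e^{h_i}Q_{\theta_i}$ on $\Ccal_i$. By Lemma \ref{lem:geom}(i), on functions supported in $\{r\le r_0\}$,
\[
Q=\sum_iQ_i+\mathrm{Err}.
\]
Both $\mathrm{Err}$ and its time derivative are bounded by a constant times
\[
\Tcal(f):=\int_{S^{(m)}}\bigl(r|\nabla f|^2+(\eps\varpi+\eps^2)f^2\bigr).
\]
Note that $\eps^2\int_{S^{(m)}}f^2$ is comparable to $\|f\|^2$. Suppose that
\begin{equation}\label{eq:orth}
\int_{\Ccal_i}f|A_i|^2dA_i=0\qquad\text{for all }i.
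\end{equation}
Let $a_i$ be given by Lemma \ref{lem:half}, and set
\[
|f|_*^2:=\sum_i\|f-a_i\cdot\nu\|_{\Ccal_i}^2 ,
\]
where $\nu$ is the normal of $S_{\theta_i}$. Since $\nabla\nu$ decays, Lemma \ref{lem:half} with $R=r_0/\eps$ gives
\begin{equation}\label{eq:T}
\Tcal(f)\le Cr_0|f|_*^2+C\eps\sum_i|a_i|^2+C\|f\|^2\le Cr_0|f|_*^2+Cr_0^{-1}\|f\|^2 ,
\end{equation}
with $C$ independent of $r_0$. We can therefore fix $r_0$ so small that
\begin{equation}\label{eq:coercive}
|f|_*^2\le -CQ(f)+C\|f\|^2 .
\end{equation}

\emph{Step 3: separating the motion of the handles.} Let $\eta_i(y)=\eta(y-i\pi)$ be a partition of unity. We take $\eta_i=1$ on $\Ccal_i$ outside the strips of half-width $\beta$ about $y=i\pi$ and $y=(i+1)\pi$, and $\eta_i$ monotone in these strips, with $|\eta'|\le C/\beta$. For real numbers $\xi_i$ put
\[
\xi=\sum_i\xi_i\eta_i,\qquad \xi_i'=\xi_i-\xi_{i-1},\qquad|\xi'|^2=\sum_i(\xi_i')^2 .
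\]
We decompose
\[
w=\xi\zeta+f,\qquad f\text{ satisfying \eqref{eq:orth}}.
\]
This is a tridiagonal system for the $\xi_i$. Its diagonal entries are bounded away from zero, because $\nu_3$ has one sign on each $\Ccal_i$. Its other entries are $O(\beta)$. So it has a unique solution, and
\begin{equation}\label{eq:L2}
\eps^2\sum_i\xi_i^2+\|\xi\varpi^{1/2}\|^2+\|f\|^2\le C\|w\|^2 .
\end{equation}

Integration by parts gives, for every $\psi$,
\begin{equation}\label{eq:ibp}
Q(\xi\zeta,\psi)=\int\xi\psi\,\Lcal\zeta\,d\mu+\sum_i\xi_i'\,b_i(\psi),
\end{equation}
where
\[
b_i(\psi):=\int_{|y-i\pi|\le\beta}\nabla\eta_i\cdot(\psi\nabla\zeta-\zeta\nabla\psi)\,d\mu .
\]
In particular,
\begin{equation}\label{eq:Qxi}
Q(\xi\zeta)=\int\xi^2\zeta\,\Lcal\zeta\,d\mu-\int\zeta^2|\nabla\xi|^2d\mu .
\end{equation}
Let $b_i^0$ be the same functional on $S_{\theta_i}$, with $q_i\nu_3$ and $e^{h_i}$ in place of $\zeta$ and $e^h$. By Lemma \ref{lem:geom}, both $b_i-b_i^0$ and its time derivative are bounded at $\psi$ by
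\begin{equation}\label{eq:berr}
C_\beta\,\eps\Bigl(\int_{\Ccal_{i-1}\cup\Ccal_i}\varpi\,(|\nabla\psi|^2+\psi^2)\Bigr)^{1/2}.
\end{equation}

\emph{Step 4: an elliptic estimate.} We claim that
\begin{equation}\label{eq:elliptic}
|f|_*^2+|\xi'|^2\le C\Ecal(w).
\end{equation}
The constants in this step are independent of $\beta$, once $\eps$ is small in terms of $\beta$.

In the strips $|\zeta|\le C(\beta+\eps)\varpi$, so $\int\zeta^2|\nabla\xi|^2d\mu\le C\beta|\xi'|^2$. Since
\[
\langle\Lcal w,f-\xi\zeta\rangle=Q(f)-Q(\xi\zeta),
\]
Lemma \ref{lem:geom}(iii), \eqref{eq:coercive}, \eqref{eq:L2} and \eqref{eq:Qxi} give
\begin{equation}\label{eq:first}
|f|_*^2\le C\Ecal(w)+C\beta|\xi'|^2 .
\end{equation}

To bound $\xi'$, take nonnegative bump functions $\psi_i$, independent of $\beta$ and $\eps$ up to translation by full periods. We require that $\psi_i$ have compact support in $\{|y-i\pi|<\pi/4\}$ and not vanish identically on $\{y=i\pi\}$. As $\beta\to0$,
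\[
b_i^0(\psi_i)\longrightarrow e^{h_i}q_i\int_{\{y=i\pi\}}\psi_i\,\partial_n\nu_3 ,
\]
where $\partial_n$ is the conormal derivative toward increasing $y$. The function $\partial_n\nu_3$ has a strict sign on this level. Thus $|b_i(\psi_i)|\ge c$. Choose signs so that $\psi=\sum_i\pm\xi_i'\psi_i$ satisfies
\[
\sum_i\xi_i'b_i(\psi)\ge c|\xi'|^2 .
\]
We have $\|\psi\|\le C\eps|\xi'|\le C\|w\|$. Since $a_i\cdot\nu$ is in the null space of $Q_i$, \eqref{eq:T} gives
\[
|Q(f,\psi)|\le C(|f|_*+\|w\|)\,|\xi'| .
\]
Insert these bounds in $\langle\Lcal w,\psi\rangle=Q(f,\psi)+Q(\xi\zeta,\psi)$ and use \eqref{eq:ibp}. The result is
\[
|\xi'|^2\le C|f|_*^2+C\Ecal(w).
\]
Together with \eqref{eq:first}, this proves \eqref{eq:elliptic} for small $\beta$. We now fix $\beta$. By \eqref{eq:T} we also have $\Tcal(f)\le C\Ecal(w)$.

\emph{Step 5: differentiation in time.} We extend $w$ to nearby times so that the extension follows the three translation fields. Using $R_1$ and $R_2$, write
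\[
f=f_0+f_1+f_2 .
\]
Here $f_1$ and $f_2$ have the parities of $\nu_1$ and $\nu_2$ under these two reflections, and $f_0$ is even under $R_1R_2$. Since $a_i\cdot\nu$ is odd under $R_1R_2$,
\begin{equation}\label{eq:f0}
\sum_i\|f_0\|_{\Ccal_i}^2\le|f|_*^2 .
\end{equation}

For $n=1,2$ put $\kappa_n=(D_t\theta)\,\partial_\theta\nu_n/\nu_n$, with $\theta$ evaluated where $\varphi=\eps y$. The zero set of $\nu_n$ does not depend on $\theta$, so $\kappa_n$ is smooth and bounded. It is even under $R_1$ and $R_2$, and its gradient on $S^{(m)}$ is $O(\varpi+\eps)$. Let $\kappa_{n,i}$ be the same function with $\theta_i$ in place of $\theta$. On $\Ccal_i$ we have $\kappa_n-\kappa_{n,i}=O(\eps)$ in $C^1$.

Keep $\xi$ constant in time, and let $f$ have time derivative
\[
\dot f=\kappa_1f_1+\kappa_2f_2 .
\]
Then $\dot w=\xi D_t\zeta+\dot f$ satisfies $\|\dot w\|\le C\|w\|$. Since
\[
\dot Q(w)=\frac{d}{dt}\bigl(Q(w)\bigr)-2\langle\Lcal w,\dot w\rangle ,
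\]
it suffices to bound the total derivative of
\[
Q(w)=Q(f)+\int(\xi^2\zeta+2\xi f)\Lcal\zeta\,d\mu-\int\zeta^2|\nabla\xi|^2d\mu+2\sum_i\xi_i'b_i(f).
\]
The derivative of the second term is $O(\|w\|^2)$, by Lemma \ref{lem:geom}(iii) and \eqref{eq:L2}. The derivative of the third is $O(|\xi'|^2)$.

For the fourth term, $b_i^0$ and its time derivative annihilate $f_1$, $f_2$ and $\dot f$, by parity. By \eqref{eq:berr} and \eqref{eq:f0}, the derivative is at most
\[
C|\xi'|\bigl(|f|_*+\Tcal(f)^{1/2}\bigr).
\]

It remains to treat $Q(f)=\sum_iQ_i(f)+\mathrm{Err}(f)$. As $\Tcal(\dot f)\le C\Tcal(f)$, the derivative of $\mathrm{Err}(f)$ is $O(\Tcal(f))$. In the derivative of $Q_i(f)$, we may replace $\kappa_n$ by $\kappa_{n,i}$. The total cost is
\[
2\sum_{i,n}Q_i\bigl(f-a_i\cdot\nu,\ (\kappa_n-\kappa_{n,i})f_n\bigr)=O\bigl(|f|_*\Tcal(f)^{1/2}\bigr).
\]
After this replacement, $f_n/\nu_n$ has zero time derivative on $\Ccal_i$. The three parts of $f$ are $Q_i$-orthogonal, and $\nu_1,\nu_2$ are Jacobi fields with Neumann boundary values. Hence
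\[
Q_i(f)=Q_i(f_0)-e^{h_i}\sum_{n=1,2}\int_{\Ccal_i}\nu_n^2\,\bigl|\nabla(f_n/\nu_n)\bigr|^2dA_i .
\]
The derivative of the first term is $O(\|f_0\|_{\Ccal_i}^2)$. The derivative of the $n$-th summand is bounded by a constant times the summand itself, which is
\[
|Q_i(f_n)|\le C\|f-a_i\cdot\nu\|_{\Ccal_i}^2 .
\]
Summing over $i$ gives $O(|f|_*^2)$. By Step 4, every term is $O(\Ecal(w))$.
\end{proof}

\begin{proposition}\label{prop:inverse}
Let $J'\supset J$ be a bounded open interval on whose closure the approximate flows are defined. For small $\eps$, the operator $\Dcal$ has a linear right inverse, in the sense of distributions, which is bounded on $L^2(d\mu\,dt)$ over $J'$ uniformly in $\eps$.
\end{proposition}

\begin{proof}
By \eqref{eq:bounds}, the functions $D_t\log d\mu$, $\operatorname{div}Z=D_t\log dA+HV$ and $\Delta h$ are bounded. So \eqref{eq:DL} and Lemma \ref{lem:geom}(ii) show that the formal adjoint satisfies
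\[
\Dcal^*\psi=-(D_t+\Lcal)\psi+O(r|\nabla\psi|+|\psi|).
\]
Let $\psi$ be smooth and compactly supported in $J'$. For a large constant $K\ge1$ put
\[
\Lambda(t)=e^{K(t-\inf J')},\qquad u=e^{\Lambda}\psi,\qquad \mathcal B=\Lcal-\Lambda' .
\]
Then $e^\Lambda(D_t+\Lcal)\psi=D_tu+\mathcal Bu$. Since $\Lambda'\ge1$,
\[
\Ecal(u)\le\|\mathcal Bu\|\,\|u\|+2\Lambda'\|u\|^2 .
\]
We also have
\[
\frac d{dt}\bigl(Q(u)-\Lambda'\|u\|^2\bigr)=2\langle\mathcal Bu,D_tu\rangle+\dot Q(u)-\Lambda''\|u\|^2+O(\Lambda'\|u\|^2).
\]
The left side integrates to zero. By Proposition \ref{prop:Qdot},
\[
\int\|D_tu+\mathcal Bu\|^2dt\ge\int\Bigl(\|\mathcal Bu\|^2+(\Lambda''-C\Lambda')\|u\|^2-C\Ecal(u)\Bigr)dt .
\]
By \eqref{eq:rgrad}, the lower order terms of $\Dcal^*$ cost another multiple of $\Ecal(u)$. Using $\Lambda''=K\Lambda'$ and absorbing $\|\mathcal Bu\|\,\|u\|$, we obtain
\[
2\int\|e^\Lambda\Dcal^*\psi\|^2dt\ge(K-C)\int\Lambda'\|u\|^2dt ,
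\]
with $C$ independent of $K$ and $\eps$.

Fix $K>C$. Then $\|\psi\|_{L^2}\le C'\|\Dcal^*\psi\|_{L^2}$ in spacetime. For $f\in L^2$, the functional $\Dcal^*\psi\mapsto\int\langle f,\psi\rangle\,dt$ therefore has norm at most $C'\|f\|_{L^2}$. Its Riesz representative in the closure of the range of $\Dcal^*$ is the required solution.
\end{proof}

\section{Embedded flows of high genus}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use parabolic H\"older norms $\|\cdot\|_{0,\alpha}$ and $\|\cdot\|_{2,\alpha}$, computed after dilating space by $\eps^{-1}$ and time by $\eps^{-2}$. At this scale the approximate flows have uniformly bounded geometry. By \eqref{eq:D}, the normal graph of $\eps u$ over $M_t$ is an MCF exactly when
\[
\eps^2\Dcal u=\eps(H-V)+\mathcal N(u).
\]
Here $\mathcal N(0)=0$, and for small $u,u'$,
\[
\|\mathcal N(u)-\mathcal N(u')\|_{0,\alpha}\le C\bigl(\|u\|_{2,\alpha}+\|u'\|_{2,\alpha}\bigr)\|u-u'\|_{2,\alpha}.
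\]

Choose an open interval $J''$ with $J\subset J''\Subset J'$. Let $\chi(t)$ be a cutoff supported in $J''$ and equal to $1$ near $J$. Let $\mathcal G$ be the right inverse of $\eps^2\Dcal$ given by Proposition \ref{prop:inverse}. Its norm on $L^2$ is at most $C\eps^{-2}$, and the dilation multiplies spacetime $L^2$ norms by $\eps^{-2}$. Interior Schauder estimates therefore give
\[
\|\mathcal Gf\|_{2,\alpha}\le C\eps^{-4}\|f\|_{0,\alpha}\qquad\text{over }\overline{J''}.
\]
By Proposition \ref{prop:formal}, $\|\eps(H-V)\|_{0,\alpha}\le C\eps^{11}$. On the ball $\|u\|_{2,\alpha}\le\eps^5$, the map
\[
u\longmapsto\mathcal G\bigl(\chi\cdot(\eps(H-V)+\mathcal N(u))\bigr)
\]
thus has values of norm at most $C\eps^6$ and Lipschitz constant at most $C\eps$. For small $\eps$ it has a fixed point $u$, which is smooth near $J$ by parabolic regularity.

Let $M_t[m]$ be the graph of $\eps u$. It is an MCF for $t\in J$. It is embedded and diffeomorphic to $M_t$, because $M_t$ has a tubular neighborhood of width $c\eps$. This gives the stated Euler characteristic.

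The function $\eps u$ is $O(\eps^4)$ in the unscaled $C^2$ norm. Away from $\Gamma_t$, interior estimates then give smooth convergence to $F_t$. The area within distance $d\ge\eps$ of $\Gamma_t$ is at most $Cd$. This proves (i).

At scale $\eps$ the surface is close to a translate of a Scherk surface of period $2\pi q_0=1/\rho$, which proves (ii). Finally, each period contributes $-4\pi+o(1)$ to the integral of $K$, and the remaining part of $K\,dA$ has bounded total variation. An arc of $\Gamma_t$ carries $m\int\rho\,d\ell+O(1)$ periods. This proves (iii).
\end{proof}

For Remark \ref{rem:boundary}, three changes suffice. We add a Dirichlet condition on $\partial\Sigma$ to \eqref{eq:trans}. In Section 4 we use only functions vanishing near the boundary. In the proof above we let $\chi$ vanish near the boundary too, and take the H\"older norms on a compact neighborhood of its support in the interior.

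\section{Limits for high genus}

\begin{proof}[Proof of Corollary \ref{cor:super}]
Fix a compact interval $J\subset I$ and an earlier time in $I$. At that time, replace each component of multiplicity $n$ by $n$ distinct nearby parallel surfaces, and let them flow. If they are close enough, the flows exist beyond $J$ and are smoothly close to $F$.

The copies of one component are graphs over it, and these graphs stay ordered by the maximum principle. So the union has only transverse double curves and no triple points. Apply Theorem \ref{thm:main} to it, with any handle density defined near $J$. A diagonal sequence gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mult}]
Let $Y=3x_3^2-|x|^2$. By the stable manifold theory of the round sphere \cite{St}, there is a convex flow shrinking to the origin at time $0$ with the following property. After dilation by $(-t)^{-1/2}$, it is the graph of $(-t)^{1/2}(Y+o(1))$ over the sphere of radius $2$, with the error measured in $C^1$.

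Zero is a regular value of $Y$ on the sphere. So for $t$ near $0$, this flow and the round sphere of radius $2\sqrt{-t}$ form a crossing flow with two double curves. After a parabolic dilation it is a crossing flow on $(-2,0)$. Its tangent flow at the origin is the sphere with multiplicity two.

Apply Theorem \ref{thm:main} on $[-1,-1/j]$ and take a diagonal sequence. The surfaces are connected, since each tower joins all four of its wings.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conc}]
Approximate the prescribed measures by smooth positive densities. Transport each density to a time slightly later than $t_1$, and solve \eqref{eq:rho} backward from there. This gives handle densities near $[t_0,t_1]$ whose values at $t_1$ converge weakly to the prescribed measures. Theorem \ref{thm:main} and a diagonal sequence finish the proof.
\end{proof}

\end{document}
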